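# Honeycombs are hyperbolic curves: a measure-preserving map from Hermitian pairs to honeycombs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Knutson–Tao theorem, recently reproved by Moitra, Postnikov and Woodruff, says that the spectra of Hermitian triples $A,B,A+B$ are exactly the boundaries of honeycombs. We lift this equality of sets to an explicit, continuous, measure-preserving map from Hermitian pairs onto honeycombs. Two pairs have the same honeycomb if and only if they have the same curve $\det(w-xA-yB)=0$. Thus the cone of $n$-honeycombs is canonically homeomorphic to the space of hyperbolic plane curves of degree $n$.

## 1. Introduction

### 1.1 Notation

Fix $n\ge2$ and put $d=n(n+3)/2$. Let $T_m=\{\alpha\in\mathbb Z_{\ge0}^3:\alpha_1+\alpha_2+\alpha_3=m\}$, and let $e_1,e_2,e_3$ be the unit vectors of $\mathbb Z^3$. Identify $\mathbb R^d$ with the functions $h$ on $T_n$ satisfying $h_{0,n,0}=0$. Such a function is a *hive* if
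$$R^a_\gamma(h):=h_{\gamma+2e_a}+h_{\gamma+e_b+e_c}-h_{\gamma+e_a+e_b}-h_{\gamma+e_a+e_c}\le0$$
whenever $\gamma\in T_{n-2}$ and $\{a,b,c\}=\{1,2,3\}$. It is *strict* if all these inequalities are strict. The *boundary* $\partial h=(\lambda(h),\mu(h),\nu(h))$ is given by
$$\lambda_i=h_{i,n-i,0}-h_{i-1,n-i+1,0},\quad \mu_i=h_{0,i,n-i}-h_{0,i-1,n-i+1},\quad \nu_i=h_{i,0,n-i}-h_{i-1,0,n-i+1}.$$

Hives form a polyhedral cone $\mathrm{Hive}_n$, which is linearly isomorphic to the cone of $n$-honeycombs [KT99]. The honeycomb of $h$ is the corner locus of $s\mapsto\max_\alpha(h_\alpha+\langle\alpha,s\rangle)$, drawn in the coordinates $(s_2-s_1,s_3-s_2,s_1-s_3)$. Its boundary rays have positions $\lambda,\mu,-\nu$. We use two elementary facts: a hive extends to a concave function on the triangle, and $\partial$ is proper on $\mathrm{Hive}_n$.

Let $\mathcal H$ be the space of pairs $P=(A,B)$ of Hermitian $n\times n$ matrices. We write $\lambda,\mu,\nu$ for the decreasing spectra of $A,B,A+B$, and $V(\lambda)=\prod_{i<j}(\lambda_i-\lambda_j)$. For any complex pair put
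$$\chi(A,B)=\det(wI-xA-yB),$$
regarded as a point of $\mathbb C^d$ through its coefficients. The map $\chi$ is proper on $\mathcal H$, so $\mathcal C_n=\chi(\mathcal H)$ is closed in $\mathbb R^d$.

By the Helton–Vinnikov theorem [HV], $\mathcal C_n$ is the set of *hyperbolic* forms of degree $n$: those that are monic in $w$ and have only real roots $w$ for real $x,y$. Our proofs do not use this description.

### 1.2 Previous results

Knutson and Tao [KT99] proved that $\partial(\mathrm{Hive}_n)$ is the set of spectra $(\lambda,\mu,\nu)$ of Hermitian pairs. This is the main theorem of Moitra–Postnikov–Woodruff [MPW], who give an axiomatic proof.

Knutson and Tao also showed that, for independent Haar-random $A,B$ with given spectra, the density of $\nu$ is the volume of the polytope $\partial^{-1}(\lambda,\mu,\nu)$, up to Vandermonde factors [KT01]. Neither theorem assigns a honeycomb to a pair of matrices. In [KT01] they ask for a canonical measure-preserving map that does so.

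The closest results I know are the following.

* Speyer [Sp] showed that, for positive definite $X_1,X_2,X_3$, the logarithms of the coefficients of $\det(\sum x_aX_a)$ form a hive up to a bounded error. He also showed that every hive arises this way up to a bounded error.
* Alekseev, Podkopaeva and Szenes [APS] gave a tropical description of the law of $\nu$.
* Danilov and Koshevoy [DK] conjectured a variational formula for a hive attached to $(A,B)$, and verified it for $n\le3$ and for commuting pairs. Appleby and Whitehead [AW] proposed a variant, in which Lombard [Lom] found an obstruction.
* Toric degenerations give continuous integrable systems with polytope images on suitable projective varieties [HK]. They depend on a polarization and on a choice of degeneration.

### 1.3 The new result

Given $P=(A,B)$, solve
$$Y'=\Phi Y,\qquad \Phi(z)=\frac1{2\pi i}\Big(\frac Az+\frac B{z-1}\Big),\qquad Y(\tfrac12)=I \tag{1}$$
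in the upper half-plane. For $P\in\mathcal H$, the matrix $\Phi$ is skew-Hermitian on the real axis. Hence $Y^*Y$ takes constant values $X_1$, $X_2=I$, $X_3$ on the intervals $(-\infty,0)$, $(0,1)$, $(1,\infty)$. Define positive numbers $Z_\alpha(P)$ by
$$\det(x_1X_1+x_2X_2+x_3X_3)=\sum_{\alpha\in T_n}Z_\alpha(P)\,x^\alpha,$$
and put
$$\Psi_t(P)_\alpha=\frac1t\log Z_\alpha(tP),\qquad \Psi(P)_\alpha=\limsup_{t\to\infty,\ P'\to P}\Psi_t(P')_\alpha. \tag{2}$$

**Theorem.**

1. The map $\Psi$ is continuous from $\mathcal H$ onto $\mathrm{Hive}_n$, and $\partial\Psi(A,B)$ consists of the spectra of $A,B,A+B$. Moreover $\Psi_t\to\Psi$ in $L^1_{\rm loc}(\mathcal H)$.
2. There is a locally Hölder homeomorphism $S:\mathrm{Hive}_n\to\mathcal C_n$ with $S\circ\Psi=\chi$. In particular, $\Psi(A,B)=\Psi(A',B')$ if and only if $xA+yB$ and $xA'+yB'$ have the same spectrum for all real $x,y$.
3. The map $\Psi$ sends the measure
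$$\mathfrak m=\frac{dA\,dB}{V(\lambda)V(\mu)V(\nu)}$$
to $\kappa_n$ times Lebesgue measure on $\mathrm{Hive}_n$, for a constant $\kappa_n>0$.
4. Let $A,B$ be independent and Haar-random with simple spectra $\lambda,\mu$. Then $\Psi(A,B)$ has density proportional to $V(\nu(h))$ on the polytope of hives with $\lambda(h)=\lambda$ and $\mu(h)=\mu$. Suppose also that $\nu$ is simple and that $(\lambda,\mu,\nu)$ is an attained regular value of the spectrum map. Then, conditionally on $\nu$, the hive $\Psi(A,B)$ is uniform on $\partial^{-1}(\lambda,\mu,\nu)$.

Here the spectrum map takes values in the hyperplane given by the trace condition.

Part 1 contains the main theorem of [MPW], and part 4 contains the volume formula of [KT01]. Neither result is used in the proof. Parts 3 and 4 provide the measure-preserving map that Knutson and Tao asked for. Part 2 identifies what a honeycomb records: its boundary gives the spectra of three members of the pencil $xA+yB$, and the whole honeycomb is equivalent to the spectra of all members.

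**Plan.** Section 2 shows that $P\mapsto(X_1,X_3)$ is a diffeomorphism and computes its Jacobian. Section 3 puts coordinates on its target. Section 4 shows that a typical point with coordinates near $th$ has a limiting rescaled curve $S(h)$. Section 5 shows that $S$ preserves measure, and Section 6 that it is injective.

**Sources of ideas.** The monodromy map with this reality condition appears in Alekseev–Malkin [AM]. The coefficients $Z_\alpha$ are Speyer's. Section 3 uses the coordinates of Fock–Goncharov [FG], and Lemma 3 is an Archimedean version of results of Kamnitzer [Ka] and Goncharov–Shen [GS]. The link between WKB limits and harmonic maps comes from [KNPS]. Related limits for Gelfand–Tsetlin patterns are studied in [ALL, ANXZ].

Constants $C,c>0$ may change from line to line. We abbreviate plurisubharmonic to *psh*; see [Hö] for the standard facts about such functions.

## 2. The monodromy map

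For a complex pair $(A,B)$, solve (1) on $\mathbb C\setminus((-\infty,0]\cup[1,\infty))$. Let $X_1$ and $X_3$ be the constant values of $Y(x-i0)^{-1}Y(x+i0)$ for $x<0$ and $x>1$. For Hermitian pairs we have $Y(\bar z)^*Y(z)=I$, so this agrees with the earlier definition.

The matrices $X_1$, $X_3^{-1}$ and $X_3^{-1}X_1$ are the monodromies around $0$, around $1$, and around both. By Gronwall's inequality, $X_1^{\pm1}$, $X_3^{\pm1}$ and $Z_\alpha$ are entire functions of exponential type on $\mathfrak{gl}_n^2$.

Define an entire function of $A$, with eigenvalues $\lambda_i$, by
$$j(A)=\prod_{i<l}\frac{\sinh((\lambda_i-\lambda_l)/2)}{(\lambda_i-\lambda_l)/2}=\prod_{k\ge1}j_k(A),\qquad j_k(A)=\prod_{i<l}\Big(1+\frac{(\lambda_i-\lambda_l)^2}{4\pi^2k^2}\Big).$$
Call $(A,B)$ *nonresonant* if $j(A)j(B)j(A+B)\ne0$. Hermitian pairs are nonresonant.

For a nonresonant pair, the Frobenius method gives $Y=G(z)z^{L/2\pi i}$ near $0$, with $G$ holomorphic and invertible and $L$ conjugate to $A$. There are similar expressions at $1$ and $\infty$. Writing $\sim$ for conjugacy, we get
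$$X_1\sim e^A,\qquad X_3^{-1}\sim e^B,\qquad X_3^{-1}X_1\sim e^{A+B}. \tag{3}$$

Let $\mathcal P$ be the space of positive definite matrices, with its invariant measure $d^\times X=(\det X)^{-n}dX$.

**Lemma 1.** The map $P\mapsto(X_1,X_3)$ is a $U(n)$-equivariant diffeomorphism $\mathcal H\to\mathcal P^2$, and
$$d^\times X_1\,d^\times X_3=j(A)j(B)j(A+B)\,dA\,dB .$$

*Proof.* Suppose that two pairs close to a given nonresonant pair have the same $X_1,X_3$. Their exponents $L$ at $0$ agree, since both are obtained from $X_1$ by the same local branch of the logarithm. The same holds at $1$ and $\infty$. The quotient $\tilde YY^{-1}$ of their solutions is therefore holomorphic on the sphere, so it equals $I$.

Thus the holomorphic monodromy map is locally injective, and hence locally biholomorphic, at nonresonant pairs. By (3), its restriction $\mathcal H\to\mathcal P^2$ is proper. It is therefore a covering of a simply connected space, hence a diffeomorphism. Equivariance is clear.

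Let $J(A,B)$ be the complex Jacobian multiplied by $(\det X_1\det X_3)^{-n}$. It is entire of exponential type and vanishes only at resonant pairs.

On the subspace $B=0$ we have $X_1=e^A$ and $X_3=I$. Variation of constants gives $\delta X_3=-Y(1)^{-1}(\delta B)Y(1)$ there. The differential is block triangular, so the formula for the Jacobian of $\exp$ gives $J(A,0)=\pm j(A)^2$. In the same way,
$$J(0,B)=\pm j(B)^2,\qquad J(A,-A)=\pm j(A)^2.$$
For the last identity, use the coordinates $(A,A+B)$ and $(X_1,X_3^{-1}X_1)$, which preserve the volume forms up to sign.

Each polynomial $j_k$ is irreducible on $\mathfrak{gl}_n$. Indeed, its factors are conjugation invariant, and the symmetric group permutes the linear factors $\lambda_i-\lambda_l-2\pi ik$, $i\neq l$, transitively.

Let $m_k,m_k',m_k''$ be the orders of vanishing of $J$ along $j_k(A)=0$, $j_k(B)=0$ and $j_k(A+B)=0$. The three restrictions above show that any two of these numbers sum to $2$. Hence all three equal $1$.

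So $J/(j(A)j(B)j(A+B))$ is entire and zero-free, and it has order at most one on each line through $0$. By Hadamard's theorem it is $\pm\exp$ of a linear form. This form vanishes on $A=0$ and on $B=0$, so it is zero. ∎

## 3. Coordinates

Let $g_1$ be a diagonal matrix, let $g_2$ be the antidiagonal permutation matrix, and let $g_3$ be upper triangular. Let $D_{i,k}$ denote the minor with rows $1,\dots,k$ and columns $i+1,\dots,i+k$, with $D_{i,0}=1$. For $(i,j,k)\in T_n$ put
$$w_{ijk}=(g_1)_{11}\cdots(g_1)_{ii}\,D_{i,k}(g_3).$$
Up to sign, $w_\alpha$ is the determinant of the *$\alpha$-rows*, by which we mean the first $\alpha_a$ rows of $g_a$ for $a=1,2,3$.

The minor $D_{i,k}$ is affine in the entry $(k,i+k)$, with coefficient $D_{i,k-1}$. Its other entries lie weakly above and to the left of this one. Solving recursively, we see that arbitrary nonzero values of the $w_\alpha$, with $w_{0,n,0}=1$, determine $g_1$ and $g_3$. The entries of $g_a^{\pm1}$ are Laurent polynomials in $w$.

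For $\zeta\in\mathbb C^d$, set $w_\alpha=e^{\zeta_\alpha/2}$ and $X_a=g_a^*g_a$. Let $P(\zeta)\in\mathcal H$ be the pair corresponding to $(X_1,X_3)$ under Lemma 1. By (3),
$$\|P(\zeta)\|\le C(1+|\mathrm{Re}\,\zeta|).$$
By Cauchy–Binet, $Z_\alpha=Z_\alpha(P(\zeta))$ is the sum of $|\det|^2$ over all choices of $\alpha_a$ rows from each $g_a$. In particular $Z_\alpha\ge|w_\alpha|^2$.

Put $\mathrm{Sh}(\lambda)=\prod_{i<j}2\sinh\frac{\lambda_i-\lambda_j}2$ and $\rho_i=\frac{n+1}2-i$.

**Lemma 2.** For $U(n)$-invariant integrands, integration against $\mathfrak m$ equals a constant times integration against $Q\,dx\,dy$. Here $\zeta=x+iy$, the domain is $\{\lambda(x)\text{ decreasing},\ y\in[0,4\pi]^d\}$, and
$$Q=\frac{\mathrm{Sh}(\lambda)}{e^{\langle\rho,\lambda\rangle}}\cdot\frac{e^{\langle\rho,\mu(x)\rangle}}{\mathrm{Sh}(\mu)}\cdot\frac{e^{\langle\rho,\nu(x)\rangle}}{\mathrm{Sh}(\nu)}, \tag{4}$$
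where $\lambda=\lambda(x)$, $\mu$, $\nu$ are the spectra of $P(\zeta)$. As all gaps in these spectra tend to infinity, we have uniformly
$$Q=(1+o(1))\prod_{\alpha\in T_n:\ \alpha_1\alpha_2\alpha_3=0}\frac{|w_\alpha|^2}{Z_\alpha}. \tag{5}$$

*Proof.* Lemma 1 and Weyl's integration formula turn $\mathfrak m$ into a constant times
$$\frac{\mathrm{Sh}(\lambda)}{\mathrm{Sh}(\mu)\mathrm{Sh}(\nu)}\,d\lambda\,d^\times X_3,\qquad X_1=\mathrm{diag}(e^{\lambda_i}). \tag{6}$$
Write $X_3=u^*\mathrm{diag}(e^{\tau_i})u$ with $u$ upper unitriangular. Put $p_k=\log|D_{0,k}(g_3)|^2=\tau_1+\dots+\tau_k$ and $q_k=\log|D_{n-k,k}(g_3)|^2$. Triangular changes of variables give, up to constants,
$$d^\times X_3=e^{2\langle\rho,\tau\rangle}d\tau\,du,\qquad du=\prod_{i,k\ge1}\frac{d^2D_{i,k}(u)}{|D_{i,k-1}(u)|^2}=e^{\sum_{k<n}(q_k-p_k)}\prod_{i,k\ge1}d^2\log D_{i,k}(u).$$

For any numbers $s_0,\dots,s_n$,
$$\sum_i\rho_i(s_i-s_{i-1})=\sum_{0<k<n}s_k-\tfrac{n-1}2(s_0+s_n). \tag{7}$$
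The total exponent in $d^\times X_3$ is therefore
$$\sum_{0<k<n}(p_k+q_k-p_n)=\langle\rho,\mu(x)+\nu(x)-\lambda\rangle.$$
Adjoin the redundant phases of the diagonal entries of $g_1$ and $g_3$. The remaining change of variables to $(x,y)$ has constant Jacobian, which proves (4).

By (3), along each side of $T_n$ the $Z_\alpha$ are, up to a common factor, the elementary symmetric functions of $e^\lambda$, $e^\mu$ or $e^\nu$. When the gaps are large, the successive differences of $\log Z_\alpha$ along a side equal the corresponding spectrum up to $o(1)$. Also $\mathrm{Sh}(\cdot)=(1+o(1))e^{\langle\rho,\cdot\rangle}$, and $Z_\alpha=|w_\alpha|^2$ at the three corners. Now (7) gives (5). ∎

Let $\Xi=([0,1]+i[0,4\pi])^d$.

**Lemma 3.** Fix $h\in\mathbb R^d$. Put $\zeta=th+\xi$ and $x=\mathrm{Re}\,\zeta$, and let $t\to\infty$. The following hold uniformly for $\xi\in\Xi$.

(a) If $h$ is a strict hive, the spectra of $P(\zeta)$ are $\partial x+o(1)$, and $\log Z_\alpha=x_\alpha+O(1)$ for all $\alpha$.

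(b) If $h$ is not a hive and lies outside a certain finite union of hyperplanes, then $|w_\alpha|^2/Z_\alpha\to0$ for some $\alpha$ with $\alpha_1\alpha_2\alpha_3=0$.

*Proof.* In this proof $\{a,b,c\}=\{1,2,3\}$, and $\mathbf 1_k$ is the $k$th standard basis vector of $\mathbb C^n$.

For $\beta\in T_{n-1}$, let $v^a_\beta$ be the column vector that is killed by the $\beta$-rows and on which row $\beta_a+1$ of $g_a$ takes the value $1$. By Cramer's rule, every row vector $y$ satisfies
$$y\,v_\beta^a=\pm\det(\beta\text{-rows},y)/w_{\beta+e_a}.\qquad\text{Hence}\qquad w_{\beta+e_a}v^a_\beta=\pm w_{\beta+e_b}v^b_\beta. \tag{8}$$
For $\gamma\in T_{n-2}$ we have
$$v^a_{\gamma+e_b}-v^a_{\gamma+e_c}=\pm r^a_\gamma\,v^a_{\gamma+e_a},\qquad r_\gamma^a=e^{R_\gamma^a(\zeta)/2}. \tag{9}$$
Indeed, the left side is killed by the $(\gamma+e_a)$-rows. The coefficient is found by applying row $\gamma_b+1$ of $g_b$ and using (8).

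For $a=1,2,3$ take $c=3,3,1$ respectively. The shapes of the three matrices give $g_av^a_\beta=\mathbf 1_{\beta_a+1}$ when $\beta_c=0$. Induction on $\beta_c$ using (9) then gives two facts.

* (i) The entries of $g_av_\beta^a-\mathbf 1_{\beta_a+1}$ are polynomials in the $r^a_\gamma$ without constant term.
* (ii) If $\beta_b=0$ and $\beta_a\le n-2$, then entry $\beta_a+2$ of $g_av^a_\beta$ is $\sum_{\gamma:\,\gamma_a=\beta_a}\pm r^a_\gamma$.

*Proof of (b).* Exclude the hyperplanes $R^a_\gamma(h)=R^a_{\gamma'}(h)$, $\gamma\ne\gamma'$. Some $R_\gamma^a(h)$ is positive, so one of the sums in (ii) has a single dominant term, which tends to infinity in modulus. By (8) and Cauchy–Binet, the squared modulus of this sum is at most $Z_{\beta+e_a}/|w_{\beta+e_a}|^2$.

*Proof of (a).* Now all $r_\gamma^a$ tend to zero. Fix any two indices $a,b$. By (i), the $n$ vectors $v^a_\beta$ with $\beta_c=0$ are asymptotically orthonormal for $X_a$, and the vectors $v_\beta^b$ are asymptotically orthonormal for $X_b$. By (8) and the min-max principle, the eigenvalues of $X_b^{-1}X_a$ are $(1+o(1))|w_{\beta+e_a}/w_{\beta+e_b}|^2$. Together with (3), this proves the claim about spectra.

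It remains to bound $Z_\alpha$ from above. For large $t$, $x$ is a hive. By concavity there is $s\in\mathbb R^3$ such that $\tilde x=x+\langle s,\cdot\rangle$ is maximal at $\alpha$. Put $X=\sum_ae^{s_a}X_a$. For each $a$ choose $b\neq a$, and take the vectors
$$e^{-s_a/2}v^a_\beta,\qquad\beta=\alpha-e_a+l(e_b-e_a),\qquad0\le l<\alpha_a .$$
There are $n$ such vectors in all. The $\alpha$-rows pair with these $v^a_\beta$ by a block diagonal matrix with unitriangular blocks. So the determinant of our $n$ vectors has squared modulus $e^{-\tilde x_\alpha}$.

By (i) and (8), the squared $X$-norm of each vector is at most
$$C\sum_{k=1}^3\exp(\tilde x_{\beta+e_k}-\tilde x_{\beta+e_a}).$$
The exponents are nonpositive at $l=0$. When $l$ increases by one, the exponents for $k=a,b,c$ change by $0$, $R^a_\gamma(x)+R^b_\gamma(x)$ and $R^a_\gamma(x)$ respectively, where $\gamma=\beta-e_a$. So they stay nonpositive.

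Hadamard's inequality now gives $\det X\le Ce^{\tilde x_\alpha}$. Since $\det X\ge Z_\alpha e^{\langle s,\alpha\rangle}$, we obtain $Z_\alpha\le Ce^{x_\alpha}$. ∎

## 4. The curve of a hive

**Proposition 4.** There is a locally Hölder map $S:\mathbb R^d\to\mathcal C_n$ with the following property. For each $h$, and for $\xi$ uniform in $\Xi$,
$$\chi\big(P(th+\xi)/t\big)\longrightarrow S(h)\quad\text{in probability as }t\to\infty.$$

We first show that $Y^*Y$ is close to a discrete harmonic map. We then control that harmonic map through its energy, which is psh in $\zeta$.

### 4.1 The geometry of $\mathcal P$

For $H=g^*g$ and $H'=g'^*g'$, let $\sigma_1\ge\dots\ge\sigma_n$ be the logarithms of the eigenvalues of $H^{-1}H'$. Put
$$\mathrm{dist}(H,H')=|\sigma|,\qquad\ell_k(H,H')=\sigma_1+\dots+\sigma_k=2\log\|\Lambda^k(g'g^{-1})\| .$$
The function $\ell_k$ is $\sqrt n$-Lipschitz in each argument. It is psh in $(g,g')$, and $\ell_n$ is pluriharmonic. The distance is also psh in $(g,g')$, because it is the maximum of $\sum_{k<n}(a_k-a_{k+1})\ell_k+a_n\ell_n$ over decreasing unit vectors $a$.

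The space $\mathcal P$ is CAT(0). We use two standard consequences [St, KS].

* The barycentre of four points, that is, the minimizer of the sum of squared distances to them, satisfies
$$\mathrm{dist}(\mathrm{bar}(H_i),\mathrm{bar}(K_i))\le\tfrac14\textstyle\sum_i\mathrm{dist}(H_i,K_i). \tag{10}$$
* If $M$ and $M'$ are the midpoints of $[H,K]$ and $[H',K']$, then
$$\mathrm{dist}(M,M')^2\le\tfrac12\mathrm{dist}(H,H')^2+\tfrac12\mathrm{dist}(K,K')^2-\tfrac14\big(\mathrm{dist}(H,K)-\mathrm{dist}(H',K')\big)^2. \tag{11}$$

### 4.2 Local asymptotics

Map the upper half-plane to the unit disc $\mathbb D$ by a fixed Möbius transformation. Equation (1) then has three poles $p_1,p_2,p_3$ on the unit circle, and
$$\Phi(z)=\frac{l_1(z)A+l_2(z)B}{\prod_a(z-p_a)}, \tag{12}$$
where $l_1,l_2$ are linearly independent polynomials of degree one.

In §4.2 and §4.3, let $t_m\to\infty$ and let $P_m\to P$ in $\mathcal H$, with $\|P_m\|\le R$. Constants depend only on $n$ and $R$, but the terms $o(t_m)$ need not be uniform.

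Let $Y_m$ be the solution for the pair $t_mP_m$, and put $H_m=Y_m^*Y_m$. On the three boundary arcs, $H_m$ equals $X_1,X_2,X_3$. We continue $Y_m$ analytically across the arcs when needed. The differential equation gives
$$|dH_m|\le\frac{Ct_m|dz|}{\min_a|z-p_a|}. \tag{13}$$

Let $\Phi$ be the coefficient matrix of the limit pair $P$. Let $\Sigma\subset\mathbb C$ consist of the poles and the points where $\Phi$ has fewer distinct eigenvalues than it has generically. Then $|\Sigma|\le C$. Write $\varrho(z)$ for the distance from $z$ to $\Sigma$.

On a disc avoiding $\Sigma$, the eigenvalues $\theta_1,\dots,\theta_n$ of $\Phi$ are holomorphic, and any two are identical or everywhere distinct. Put $f_i=2\,\mathrm{Re}\int\theta_i\,dz$.

**Lemma 5.** There is $c_0=c_0(n)>0$ with the following property. For each $z_0\in\mathbb D\setminus\Sigma$ there are invertible matrices $G_m$ such that
$$\mathrm{dist}\big(H_m(z),\,G_m^*\,\mathrm{diag}(e^{t_mf_i(z)})\,G_m\big)=o(t_m)\qquad\text{whenever }|z-z_0|\le c_0\varrho(z_0).$$

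*Proof.* We drop the index $m$.

*Step 1: choice of directions.* A nonconstant difference $\theta_i-\theta_j$ is algebraic of bounded degree. It therefore takes each value at most $q=q(n)$ times on the disc $|z-z_0|<\varrho(z_0)$. The function
$$\log\frac{(\theta_i-\theta_j)(z)}{(\theta_i-\theta_j)(z_0)},$$
normalized to vanish at $z_0$, thus omits two of the values $2\pi il$, $1\le l\le q+2$. By Montel's theorem it is $O(|z-z_0|/\varrho(z_0))$ on the disc of half the radius, with a constant depending only on $n$.

Choose a unit complex number $e$ such that every nonzero $e(\theta_i-\theta_j)(z_0)$ makes an angle at least $c(n)$ with the imaginary axis. Number the eigenvalues so that $\mathrm{Re}(e\theta_i(z_0))$ is nonincreasing.

Put $z_\pm=z_0\pm c_1\varrho(z_0)e$. Choose $c_1$ small and then $c_0$ much smaller, both depending only on $n$. On each of the directed segments $[z_-,z_+]$, $[z_-,z]$ and $[z,z_+]$ we then have
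$$\mathrm{Re}(\theta_i\,dz)>\mathrm{Re}(\theta_j\,dz)\qquad\text{if }i<j\text{ and }\theta_i\not\equiv\theta_j .$$

*Step 2: transport along a segment.* For each of these segments $[z_1,z_2]$ and each $k$, we claim that
$$2\log\|\Lambda^k(Y(z_2)Y(z_1)^{-1})\|=t\sum_{i\le k}(f_i(z_2)-f_i(z_1))+o(t). \tag{14}$$
Pass to the $k$th exterior power of the equation and subtract the scalar $\theta_1+\dots+\theta_k$. In a real parameter $s$ along the segment, the equation becomes $v'=t(M(s)+o(1))v$. The matrix $M(s)$ splits smoothly into a nilpotent block $M_0$ and a block $M_1$ whose eigenvalues have real part less than $-\gamma$, for some $\gamma>0$.

Fix $0<\eta<\gamma$. On the two blocks use the smoothly varying squared norms
$$\sum_{j\ge0}\eta^{-2j}|M_0^jv|^2\qquad\text{and}\qquad\int_0^\infty|e^{\tau(M_1+\gamma)}v|^2d\tau.$$
The norms $a,b$ of the two components of a solution satisfy
$$|a'|\le t\eta a+o(t)(a+b),\qquad b'\le-t\gamma b+o(t)(a+b).$$
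So every solution grows by a factor at most $e^{(\eta+o(1))t}$. For large $t$ the cone $b\le a$ is forward invariant, and solutions in it grow by a factor at least $e^{-(\eta+o(1))t}$. Letting $\eta\to0$ proves (14).

*Step 3: a common basis.* By the singular value decomposition, choose $G$ so that the columns $\psi_i$ of $YG^{-1}$ are orthonormal at $z_-$, and orthogonal with nonincreasing lengths at $z_+$. Normalize $f_i(z_-)=0$; other normalizations can be absorbed into $G$.

Apply (14) forwards from $z_-$ and backwards from $z_+$. At the point $z$ this gives
$$|\psi_1\wedge\dots\wedge\psi_k|^2\le e^{t(f_1+\dots+f_k)+o(t)},\qquad|\psi_k\wedge\dots\wedge\psi_n|^2\le e^{t(f_k+\dots+f_n)+o(t)},$$
and also $|\psi_1\wedge\dots\wedge\psi_n|^2=e^{t\sum f_i+o(t)}$. The Hadamard–Fischer inequality
$$|\psi_k|\,|\psi_1\wedge\dots\wedge\psi_n|\le|\psi_1\wedge\dots\wedge\psi_k|\,|\psi_k\wedge\dots\wedge\psi_n|$$
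yields $|\psi_k|^2\le e^{tf_k+o(t)}$.

The matrix with columns $e^{-tf_k/2}\psi_k$ thus has norm at most $e^{o(t)}$ and determinant of modulus $e^{o(t)}$. Its inverse therefore also has norm at most $e^{o(t)}$, which proves the lemma. ∎

### 4.3 Comparison with a discrete harmonic map

Let $N$ be a large integer, put $\varepsilon=1/N$, and let $\Gamma=\varepsilon\mathbb Z[i]\cap\mathbb D$. To each grid neighbour of $\Gamma$ outside $\mathbb D$, assign the value $X_a$ of the arc onto which it projects radially. Break ties in a fixed way.

For $U:\Gamma\to\mathcal P$, extended by these boundary values, let $E(U)$ be the sum of $\mathrm{dist}(U(z),U(z'))^2$ over the grid edges meeting $\Gamma$. Let $U^0$ minimize $E$, and put $D=\max_z\mathrm{dist}(U(z),U^0(z))$. Every vertex is joined to the boundary by at most $N$ edges. Applying (11) to the midpoint of $U$ and $U^0$, and then Cauchy–Schwarz, gives
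$$E(U)\ge E(U^0)+\frac{D^2}{2N}. \tag{15}$$

So $U^0$ is unique. At each vertex it is the barycentre of its four neighbours. By (10) and the maximum principle, $\mathrm{dist}(U^0(z),I)\le\max_a\mathrm{dist}(X_a,I)$.

**Lemma 6.** Let $U_m^0$ be the minimizer for the boundary values of $H_m$, and put
$$\delta(z)=\limsup_m t_m^{-1}\,\mathrm{dist}(U^0_m(z),H_m(z)).$$
Then $\delta(z)\le CN^{-1/3}$ for all $z\in\Gamma$ with $|z|\le\frac12$.

*Proof.* Put $r=\sqrt\varepsilon$ and $L=\log N$. Let $\Gamma'$ be the set of vertices of $\Gamma$ at distance more than $r$ from the poles. Write $\mathcal Df(z)$ for $f(z)$ minus the average of $f$ over the four neighbours of $z$. We claim that, on $\Gamma'$,
$$\mathcal D\delta(z)\le C\frac\varepsilon r\min\Big(1,\frac{\varepsilon^3}{\varrho(z)^3}\Big). \tag{16}$$

By (10), it suffices to bound the distance from $H_m(z)$ to the barycentre of its four neighbouring values, divided by $t_m$. The bound $C\varepsilon/r$ follows from (13).

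If $\varepsilon\le c_0\varrho(z)$, use Lemma 5. In the flat described there, barycentres are given by averaging the $f_i$. These functions are harmonic, and $|\theta_i|\le C/r$ on the disc of radius $\varrho(z)/2$ about $z$. Taylor expansion and Cauchy's estimate give $|\mathcal Df_i(z)|\le C\varepsilon^4/(r\varrho(z)^3)$. This proves (16). Since $|\Sigma|\le C$, the right side of (16) has sum at most $C\varepsilon/r$ over $\Gamma'$.

Next consider the neighbours of $\Gamma'$ that are not in $\Gamma'$. At those outside $\mathbb D$, (13) gives $\delta\le C\varepsilon/r$. The others lie in $\mathbb D$, at distance between $r/2$ and $r$ from a pole. There, integrating (13) gives $\delta\le CL$.

To handle the latter points, use the harmonic barrier
$$b(z)=\sum_a\mathrm{Re}\,\frac r{1+r-z\bar p_a}.$$
It is positive on $|z|\le1+\varepsilon$. It is at least $\frac14$ at points of $\mathbb D$ within $r$ of a pole, and at most $Cr$ on $|z|\le\frac12$. Moreover
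$$\sum_{\Gamma}|\mathcal Db|\le C\varepsilon^4r\sum_{a}\sum_{z\in\Gamma}|1+r-z\bar p_a|^{-5}\le C\varepsilon^2/r^2=C\varepsilon .$$

The Green function of simple random walk killed on leaving $\Gamma'$ is at most $CL$, by the standard bound for a disc. Apply the Green representation to $\delta-CLb$. For $|z|\le\frac12$ we obtain
$$\delta(z)\le CLr+C\varepsilon/r+CL(\varepsilon/r+L\varepsilon)\le CN^{-1/3}.\qquad∎$$

### 4.4 Plurisubharmonicity of the energy

Now use the boundary values $X_a(\zeta)$ of Section 3. Fix $N$, two vertices $z,z'\in\Gamma$, and an index $k$. Put $\ell(U)=\ell_k(U(z),U(z'))$. For $s\in\{0,N^{-3}\}$ define
$$F_s(\zeta)=\min_U\Big(\sqrt{E(U)}+s\,\ell(U)\Big).$$

We have $\ell(U)\ge\ell(U^0)-2\sqrt n\,D$. For $0\le\tau\le1$, inequality (15) gives
$$\sqrt{E(U)}\ge\sqrt{1-\tau^2}\,F_0+\tau D/\sqrt{2N}.$$
For large $N$, these bounds show that the functional is coercive, locally uniformly in $\zeta$. So the minimum exists and is continuous in $\zeta$.

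Taking $\tau^2=8nNs^2$ gives
$$0\le F_0+s\,\ell(U^0)-F_s\le8nNs^2F_0.$$
Comparison with $U\equiv I$ gives $F_0\le CN(1+|\mathrm{Re}\,\zeta|)$. Consequently
$$|F_s|\le CN(1+|\mathrm{Re}\,\zeta|),\qquad\big|\ell(U^0)-N^3(F_{N^{-3}}-F_0)\big|\le\frac CN(1+|\mathrm{Re}\,\zeta|). \tag{17}$$

**Lemma 7.** For each of these functions $F$ there are a convex $CN$-Lipschitz function $M_F$ on $\mathbb R^d$ and a constant $C_F$ such that
$$\mathbb E_\xi\,|F(x+\xi)-M_F(x)|\le C_F\qquad\text{for all }x\in\mathbb R^d.$$

*Proof.* We first show that $F$ is psh. This is a case of the Kiselman–Loeb minimum principle [Ki, Loe], and we give the argument.

Take a closed affine disc $\tau\mapsto\zeta(\tau)$, $|\tau|\le1$, and let $\eta>0$. On its boundary circle, choose a continuous family $U_\tau$ whose average cost exceeds the average of $F$ by less than $\eta$. Such a family is obtained by joining piecewise constant near-minimizers over short arcs. After taking Fejér means, each $U_\tau(z)$ is a positive definite trigonometric polynomial in $\tau$.

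By the matrix Fejér–Riesz theorem, $U_\tau(z)=g_z(\tau)^*g_z(\tau)$, where $g_z$ is a matrix polynomial invertible on $|\tau|\le1$. This formula extends $U_\tau$ to the disc. The boundary factors $g_a(\zeta(\tau))$ are also holomorphic. By §4.1, the cost of $U_\tau$ is subharmonic in $\tau$, since a Euclidean norm of nonnegative subharmonic functions is subharmonic. Hence $F(\zeta(0))$ is at most the boundary average of $F$ plus $\eta$. So $F$ is psh.

The function $F$ is $4\pi$-periodic in each imaginary direction. Therefore $M_F(x)=\max_yF(x+iy)$ is psh and independent of $y$, hence convex. By the growth bound in (17), it is $CN$-Lipschitz.

Given $x$, choose a maximizing $y_0\in[0,4\pi]^d$. Take a ball about $x+iy_0$, of radius depending only on $d$, that contains $x+\Xi$. For a suitable constant $C'$, the function $M_F(x)+C'N-F$ is nonnegative on this ball. Its mean over the ball is at most its central value $C'N$. The estimate follows. ∎

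By convexity, $\hat F(h)=\lim_{t\to\infty}M_F(th)/t$ exists. It is $CN$-Lipschitz.

### 4.5 Proof of Proposition 4

The functions $F$ above form a countable family $F^{(1)},F^{(2)},\dots$. Call a sequence $(t_m,\xi_m)$, with $t_m\to\infty$ and $\xi_m\in\Xi$, *typical for $h$* if
$$F(t_mh+\xi_m)/t_m\to\hat F(h)\qquad\text{for every }F\text{ in the family}.$$

Suppose that we are given $t_m\to\infty$ and sets $\Xi_m\subset\Xi$ of probability at least $\eta>0$. By Markov's inequality and a union bound, we can choose $\xi_m\in\Xi_m$ with
$$|F^{(j)}(t_mh+\xi_m)-M_{F^{(j)}}(t_mh)|\le2^{j+1}C_{F^{(j)}}/\eta\qquad\text{for all }j.$$
This sequence is typical. After passing to a subsequence, the bounded pairs $P(t_mh+\xi_m)/t_m$ converge.

Let $P$ and $P'$ be limits along typical sequences for $h$ and $h'$, where $h,h'$ lie in a fixed bounded set. We claim that, for all large $N$,
$$|h-h'|\le N^{-5}\quad\Longrightarrow\quad|\chi(P)-\chi(P')|\le CN^{-1/6}. \tag{18}$$

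Consider the quantities $\ell(U^0_m)/t_m$ for the two sequences. By (17) and the Lipschitz bound on $\hat F$, they differ asymptotically by at most $C/N+CN^4|h-h'|\le C/N$. By Lemma 6, the quantities $\ell_k(H_m(z),H_m(z'))/t_m$ therefore differ asymptotically by at most $CN^{-1/3}$, for all grid points $z,z'$ of modulus at most $\frac12$.

Choose $n+1$ grid points $z$ of modulus at most $\frac14$, at distance at least $c$ from each other and from the sets $\Sigma$ of both $P$ and $P'$. Put $a=\lceil N^{5/6}\rceil/N$. For $e\in\{1,1+i,\dots,1+ni\}$, the point $z'=z+ae$ is again a grid point.

By Lemma 5, $\ell_k(H_m(z),H_m(z'))/t_m$ converges to the sum of the $k$ largest numbers $2a\,\mathrm{Re}(e\theta_i(z))$, up to an error $O(a^2)$. So the sorted vectors $(\mathrm{Re}(e\theta_i(z)))_i$ for $P$ and $P'$ differ by at most
$$C(N^{-1/3}/a+a)\le CN^{-1/6}.$$

For $k\le n$, expand
$$\sum_i\big(2\,\mathrm{Re}(e\theta_i)\big)^k=\sum_{l=0}^k\binom kl e^l\bar e^{\,k-l}\sum_i\theta_i^l\bar\theta_i^{\,k-l}.$$
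The $n+1$ ratios $e/\bar e$ are distinct. Vandermonde inversion thus recovers $\mathrm{tr}\,\Phi(z)^k$ with error $O(N^{-1/6})$. By (12), interpolation at the $n+1$ chosen points recovers the form $\mathrm{tr}(xA+yB)^k$ with the same order of error. Newton's identities now give (18).

Taking $h=h'$ in (18) shows that $\chi(P)$ depends only on $h$. Call it $S(h)$. Then (18) says that $S$ is locally Hölder with exponent $1/30$.

If convergence in probability failed, we could choose a typical sequence along which the curves stay a fixed distance from $S(h)$. This contradicts the definition of $S(h)$. ∎

## 5. The map $S$ preserves measure

From now on we restrict $S$ to $\mathrm{Hive}_n$. A curve in $\mathcal C_n$ determines the three spectra $\lambda,\mu,\nu$. By Lemma 3(a) and continuity,
$$\text{the spectra of }S(h)\text{ are }\partial h,\qquad\text{for every }h\in\mathrm{Hive}_n. \tag{19}$$
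Let $\mathcal C_n^\circ$ be the dense, relatively open set of curves for which all three spectra are simple.

**Proposition 8.** Let $f$ be bounded and continuous on $\mathbb R^d\times\mathcal C_n$, and zero unless its second argument lies in a fixed compact subset of $\mathcal C_n^\circ$. Then
$$\lim_{t\to\infty}\int_{\mathcal H}f(\Psi_t,\chi)\,d\mathfrak m=\kappa_n\int_{\mathrm{Hive}_n}f(h,S(h))\,dh,$$
where $\kappa_n>0$ depends only on $n$.

*Proof.* The measure $\mathfrak m$ is homogeneous of degree $2n^2-3\binom n2=d$. Rescale the pairs by $t$ and apply Lemma 2. Substitute $\zeta=th+\xi$ and average over $\mathrm{Re}\,\xi$. The integral on the left becomes
$$\kappa_n\int_{\mathbb R^d}\mathbb E_\xi\Big[f\Big(\big(t^{-1}\log Z_\alpha\big)_\alpha,\ \chi\big(P(\zeta)/t\big)\Big)\,Q(\zeta)\,\mathbf 1_{\{\lambda(\mathrm{Re}\,\zeta)\text{ decreasing}\}}\Big]\,dh .$$

Wherever the integrand is nonzero, we have $\|P(\zeta)\|\le Ct$, and all spectral gaps are at least $ct$. By (5), $Q\le2$ there for large $t$.

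For a strict hive $h$, the expectation tends to $f(h,S(h))$, by Lemma 3(a), formula (4) and Proposition 4. For almost every $h$ that is not a hive, it tends to zero, by Lemma 3(b) and (5). Dominated convergence therefore applies on each cube $[-M,M]^d$.

It remains to show that, for a large fixed $M$, the complement of this cube contributes $o(1)$. Since $|w_\alpha|^2\le Z_\alpha\le e^{Ct}$, no coordinate of $h$ can exceed $M$.

Use the variables $\lambda,\tau,u$ from the proof of Lemma 2. In the relevant region, $|\lambda|,|\tau|\le Ct$ and $\|u\|\le e^{Ct}$, and the density of (6) is at most $e^{Ct}$. If some $h_\alpha<-M$, then one of the nonzero polynomials $D_{i,k}(u)$ has modulus at most $e^{(C-M/2)t}$.

For a fixed nonzero polynomial, the set where its modulus is at most $\eta<1$ has volume at most $CR^C\eta^c$ in a ball of radius $R\ge1$. The contribution is therefore at most $e^{(C-cM)t}$, which tends to zero if $M$ is large. ∎

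Take $f$ depending only on the curve. Pairs with a repeated eigenvalue form a null set, as do hives with a repeated boundary entry. Using (19), we obtain
$$\chi_*\mathfrak m=\kappa_nS_*(dh),\qquad\chi_*(dA\,dB)=\kappa_nS_*\big(V(\lambda(h))V(\mu(h))V(\nu(h))\,dh\big). \tag{20}$$

By (19) and the properness of $\partial$, the map $S$ is proper, so its image is closed. The measure $\chi_*(dA\,dB)$ has support $\mathcal C_n$. Hence (20) shows that **$S$ is onto**.

## 6. Injectivity and proof of the theorem

Fix $\alpha\in T_n$, and consider the psh functions
$$u_t(P)=t^{-1}\log|Z_\alpha(tP)|$$
on the complex space $\mathfrak{gl}_n^2$. For $t\ge1$ they are locally uniformly bounded above, and $u_t(0)\ge0$. So every sequence $t_m\to\infty$ has a subsequence along which $u_{t_m}$ converges in $L^1_{\rm loc}$ to a psh function $u\not\equiv-\infty$. Fix such a subsequence. Hartogs' lemma gives
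$$\limsup_m u_{t_m}(P_m)\le u(P)\qquad\text{whenever }P_m\to P. \tag{21}$$

**Lemma 9.** We have $u=\tilde u\circ\chi$ for a psh function $\tilde u$ on $\mathbb C^d$. Moreover $u_{t_m}\to u$ in $L^1_{\rm loc}(\mathcal H)$.

*Proof.* Fix $P$. Along two fixed monodromy loops, the spectral radius of $\Phi(z)$ is at most $C(1+|\chi(P)|)$. Cover the loops by finitely many short arcs. On each arc, choose a Hermitian norm in which $\|\Phi(z)\|$ exceeds this bound by at most $1$, for all pairs near $P$. The changes of norm cost a factor independent of $t$. Gronwall's inequality therefore gives
$$u(P)\le C(1+|\chi(P)|). \tag{22}$$

We now use a theorem of Beauville [Be, Théorème 1.4], for polynomial matrices of degree one. It says that, for a smooth curve $p$ of genus $g$, the group $PGL_n$ acts freely on $\chi^{-1}(p)$ with quotient $\mathrm{Pic}^{g-1}\setminus\Theta$. In particular, this fibre is nonempty and irreducible.

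By generic smoothness, over a nonempty Zariski open set $\Omega\subset\mathbb C^d$ the map $\chi$ is a surjective submersion whose fibres are connected smooth affine varieties. A psh function that is bounded above on such a variety extends to a smooth projective compactification, so it is constant.

By (22), $u=\tilde u\circ\chi$ over $\Omega$. Local holomorphic sections of $\chi$ show that $\tilde u$ is psh. By (22) again, $\tilde u$ extends to a psh function on $\mathbb C^d$. The psh functions $u$ and $\tilde u\circ\chi$ agree almost everywhere, hence everywhere.

For the second claim, choose real linear coordinates on $\mathcal H$ and complexify them. Pull back by the map $\tau\mapsto(L(\tau_j+\tau_j^{-1}))_j$, for any $L>0$. The pulled-back functions converge in $L^1_{\rm loc}$ off the critical set, and hence everywhere by psh compactness.

Their averages over the tori $|\tau_j|=e^{s_j}$ are convex in $s$ and converge in $L^1_{\rm loc}$. So they converge at $s=0$. This says that $\int u_{t_m}\to\int u$ for the product arcsine measure on the real cube $[-2L,2L]^{2n^2}$. By (21) and dominated convergence, $\int(u_{t_m}-u)_+\to0$ for the same measure. Together these give $L^1$ convergence on the cube. ∎

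By Lemma 9 and Proposition 8, the image of Lebesgue measure under $h\mapsto(S(h),h_\alpha)$ is carried by the graph of $\tilde u$. Thus
$$\tilde u(S(h))=h_\alpha\qquad\text{for almost every hive }h. \tag{23}$$
To extend this to every hive, we use a Remez-type estimate; compare [Br].

**Lemma 10.** Let $v$ be psh on $\mathbb C^d$, let $p\in\mathbb R^d$ satisfy $v(p)>-\infty$, and let $\delta>0$. Then, for every $L$, the set
$$E_r=\{q\in\mathbb R^d:|q-p|\le r,\ v(q)\le v(p)-\delta\}$$
has volume $O(r^L)$ as $r\to0$.

*Proof.* Let $M(r)$ be the maximum of $v$ on the complex ball of radius $r$ about $p$. It is convex in $\log r$ and decreases to the finite limit $v(p)$ as $r\to0$. Therefore
$$\omega:=M(4r)-M(r)+r=o\big(1/\log(1/r)\big).$$

The function $\phi(z)=(v(p+rz)-M(4r))/\omega$ is nonpositive for $|z|\le4$, and its maximum on the unit ball is at least $-1$. The real unit ball is not pluripolar. So the two-constants theorem gives a real point $x_0$ with $|x_0|\le1$ and $\phi(x_0)\ge-C$.

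For each real unit vector $e$, the function $\phi(x_0+\tau e)$ is subharmonic and nonpositive on $|\tau|<3$, and is at least $-C$ at $\tau=0$. By the Riesz decomposition and Harnack's inequality, on $|\tau|\le2$ it is at least
$$-C+\int\log|\tau-\tau'|\,d\sigma(\tau'),$$
where $\sigma$ is a positive measure of mass at most $C$. Jensen's inequality gives $\int_{-2}^2e^{-c\phi(x_0+\tau e)}d\tau\le C$.

In polar coordinates about $x_0$, the integral of $e^{-c\phi}$ over the real unit ball is therefore at most $C$. Hence $\mathrm{vol}(E_r)\le Ce^{-c\delta/\omega}$, which is $O(r^L)$ for every $L$. ∎

**Lemma 11.** For every hive $h$, we have $\tilde u(S(h))=h_\alpha$.

*Proof.* Put $p=S(h)$. By (23), the continuity of $S$ and the upper semicontinuity of $\tilde u$, we have $\tilde u(p)\ge h_\alpha$. Suppose that $\tilde u(p)>h_\alpha+2\delta$ for some $\delta>0$. Form the sets $E_r$ of Lemma 10 for $v=\tilde u$.

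By (23) and Hölder continuity, for small $r$ almost every hive within $cr^{30}$ of $h$ is mapped by $S$ into $E_r$. This part of the cone contains a ball of radius $c'r^{30}$ at distance at least $c'r^{30}$ from the boundary of the cone. On that ball the Vandermonde factors in (20) are bounded below by a power of $r$. Hence, for some $L_0$,
$$\mathrm{vol}\big(\mathcal H\cap\chi^{-1}(E_r)\big)\ge c\,r^{L_0}. \tag{24}$$

On the other hand, these preimages lie in a fixed ball of $\mathcal H$. Since $\chi$ is dominant, some $d\times d$ minor $\Delta$ of its Jacobian is a nonzero polynomial. The part of the ball where $|\Delta|\le\eta$ has volume at most $C\eta^c$. On the rest, fix the coordinates not belonging to this minor, and apply the area formula and Bézout's bound. This gives
$$\mathrm{vol}\big(\mathcal H\cap\chi^{-1}(E_r)\big)\le C\eta^c+C\,\mathrm{vol}(E_r)/\eta .$$
Take $\eta$ to be a high power of $r$. By Lemma 10, the left side is $O(r^L)$ for every $L$. This contradicts (24). ∎

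**Proof of the theorem.** Lemma 11 holds for every $\alpha$, so $S$ is injective. It is also continuous, proper and onto, so it is a homeomorphism $\mathrm{Hive}_n\to\mathcal C_n$.

By Lemmas 9 and 11, every subsequential limit $u$ equals $(S^{-1}\circ\chi)_\alpha$ at every point of $\mathcal H$. Hence $\Psi_t\to S^{-1}\circ\chi$ in $L^1_{\rm loc}(\mathcal H)$.

This convergence and the continuity of the limit show that the upper limit in (2) is at least $(S^{-1}\chi(P))_\alpha$. Inequality (21) shows that it is at most this value. So $\Psi=S^{-1}\circ\chi$. Together with (19), this proves parts 1 and 2. Part 3 is now (20).

For part 4, disintegrate (20) over $(\lambda,\mu)$ or over $(\lambda,\mu,\nu)$. This gives both assertions for almost every value of the parameters.

The Haar measures depend weakly continuously on $(\lambda,\mu)$. The conditional measures given by the coarea formula depend weakly continuously on $(\lambda,\mu,\nu)$ near a regular value, because the spectrum map is a proper submersion there. Lebesgue measure on the slices of a polyhedral cone under a proper linear projection is weakly continuous over the interior of the image. By part 1, the parameters in part 4 lie in these interiors. Since $\Psi$ is continuous, both assertions extend to all the stated parameters. ∎

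## 7. Direct sums

The overlay of honeycombs corresponds to the operation
$$(h\oplus h')_\alpha=\max_\beta(h_\beta+h'_{\alpha-\beta})$$
on hives. Determinants multiply under direct sums, and all $Z_\alpha$ are positive. So the approximating maps satisfy
$$\Psi_t(P\oplus P')=\Psi_t(P)\oplus\Psi_t(P')+O(1/t),$$
uniformly in $P$ and $P'$.

The limit $\Psi$ does not always take direct sums to overlays. In fact, no boundary-preserving map with the fibres described in part 2 can do so. To see this, take
$$P=(\mathrm{diag}(-1,0,1),\ \mathrm{diag}(0,1,-1)),\qquad P'=(A_0\oplus0,\ B_0\oplus0),$$
where $A_0$, $B_0$ and $A_0+B_0$ are $2\times2$ matrices with spectrum $(1,-1)$. Both pairs have $\lambda=\mu=\nu=(1,0,-1)$.

Hives of size at most two are determined by their boundaries, and the overlay formula gives $h_{111}=1$ for both pairs. So a map taking direct sums to overlays must identify $P$ and $P'$. However, $\chi(P)$ is a product of three linear forms, while $\chi(P')=w(w^2-x^2+xy-y^2)$ is not.
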